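\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,microtype}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainProp}[MainThm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\lra}{\longrightarrow}

\title{Pontryagin classes of topological $\mathbb{R}^4$-bundles}
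\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Euler class and the Pontryagin classes are shown to be algebraically
independent in $H^*(B\mathrm{STop}(4);\mathbb{Q})$, which settles the case left
open by Galatius and Randal-Williams. They are detected by bundles over
$\mathbb{CP}^\infty$ made from circle actions on homology 3-spheres. It follows
that some $\mathbb{R}^4$-bundle over $S^8$ has $p_2\neq0$, and that the
Mumford--Morita--Miller classes of topological 4-manifold bundles satisfy no
universal linear relation in positive degrees.
\end{abstract}
\maketitle

Let $\Top(d)$ be the group of homeomorphisms of $\bR^d$ fixing the origin, and
$\STop(d)$ its orientation-preserving subgroup. An oriented fibre bundle with
fibre $\bR^{2n}$ has an Euler class, and since $B\mathrm{O}\to B\Top$ is a
rational equivalence it also has rational Pontryagin classes. These define a
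ring homomorphism
\begin{equation}\label{eq:main}
\bQ[e,p_1,p_2,\ldots]\lra H^*(B\STop(2n);\bQ).
\end{equation}
Vector bundles satisfy $p_n=e^2$ and $p_i=0$ for $i>n$, and so do all
$\bR^2$-bundles. Weiss \cite{Weiss} discovered that these relations fail for
large $n$. Galatius and Randal-Williams \cite{GRW} then proved that
\eqref{eq:main} is injective for $2n\geq6$, and Krannich and Kupers \cite{KK}
that every $p_i$ is non-zero on $\pi_{4i}(B\Top(d))$ for $d\geq6$.

In dimension four, \cite{GRW} gives algebraic independence only in
$H^*(B\STop(4);\bZ)\otimes\bQ$. The examples used there live over classifying
spaces of finite groups, and the passage to rational cohomology needs a
finiteness theorem \cite{Kupers} which does not cover this dimension. As is
pointed out in \cite[\S1.2]{GRW}, this leaves open whether $e^2$ and $p_2$ can
differ for an $\bR^4$-bundle over a closed 8-manifold. The injectivity of
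\eqref{eq:main} for $2n=4$ is also recorded as unknown in \cite[\S1]{LX}. Our
main result answers both questions.

\begin{MainThm}\label{thm:main}
The map \eqref{eq:main} is injective for $2n=4$. More precisely, every non-zero
polynomial in $e,p_1,p_2,\ldots$ is non-zero on some oriented $\bR^4$-bundle
over $\CP^\infty$.
\end{MainThm}

For example, with $t$ the generator of $H^2(\CP^\infty)$, one of our bundles has
\begin{equation}\label{eq:example}
e=42\,t^2,\qquad p_1=-83\,t^2,\qquad p_2=2916\,t^4,
\end{equation}
so that $p_2-e^2=1152\,t^4$. Adding a trivial line shows that the $p_i$ are also
algebraically independent in $H^*(B\Top(5);\bQ)$.

Our argument has a parallel in the way in which Randal-Williams \cite{RW} separates
$e^2$ from $p_n$. He works with block bundles, on which both classes are still
defined. The Euler class is fixed by the fibre homotopy type, whereas the
Pontryagin classes may be varied as long as the signature theorem is respected,
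and the non-vanishing of certain coefficients of the Hirzebruch class does the
rest. We compare the same classes on another kind of generalised bundle, whose fibres
are cones on a homology 3-sphere $\Sigma$. A circle action on $\Sigma$ gives
such an object over $\CP^\infty$. Its Euler class is read off from the Euler
number of the action, while its Hirzebruch class also depends on the exceptional
orbits. We compute it by combining localisation with the family signature
theorem, as is done for cyclic groups in \cite[\S4]{GRW}. To obtain an actual
$\bR^4$-bundle, the cone points have to be removed in all fibres at once.

\begin{MainProp}\label{prop:fill}
Let $\Sigma$ be an oriented integral homology 3-sphere. Every oriented fibre
bundle with fibre $\Sigma$ over a CW complex is the fibrewise boundary of an
oriented bundle of compact contractible topological 4-manifolds.
\end{MainProp}

Over a point this is a theorem of Freedman \cite[9.3C]{FQ}, and over a
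2-complex it follows from the isotopy theorem of Perron and Quinn, in the form
given in \cite{OP}. The analogue for fillings of dimension at least six is due
to Galatius and Randal-Williams \cite{GRWAlex}, who name dimension four as their
motivation, and that for dimension five to Krannich and Kupers
\cite[Theorem 6.18]{KKop}. Those arguments do not apply in dimension four, so we
prove Proposition \ref{prop:fill} in Sections \ref{sec:caps} and
\ref{sec:fill}. The proof uses Casson's finger moves \cite{Casson} to reduce to
unparametrised 4-manifold topology with abelian fundamental groups.

Section \ref{sec:more} contains two consequences. The class $p_2$ is non-zero on
$\pi_8(B\Top(4))$, and every Mumford--Morita--Miller class of positive degree,
such as $\kappa_{e^2}-\kappa_{p_2}$, is non-zero on some topological bundle of
closed 4-manifolds. We do not decide whether $p_i$ is non-zero on
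$\pi_{4i}(B\Top(4))$ for $i\geq3$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section we assume Proposition \ref{prop:fill}, and cohomology has
rational coefficients. Let $\cL=\sum_k\cL_k$ be the Hirzebruch class, associated
to the series
\[
z\coth z=\sum_{k\geq0}\beta_kz^{2k},\qquad
\beta_k=\frac{2^{2k}B_{2k}}{(2k)!}\neq0.
\]
The coefficient of $p_k$ in $\cL_k$ is non-zero, so we may use
$e,\cL_1,\cL_2,\ldots$ as polynomial generators of the source of
\eqref{eq:main}. For a polynomial $c$ in these classes and an oriented
topological bundle $\pi:E\to B$ of closed 4-manifolds, with vertical tangent
microbundle $T_\pi E$, we write $\kappa_c(\pi)=\pi_!(c(T_\pi E))$. If $B$ is
simply connected, then the family signature theorem \cite{RWsign} says that
$\kappa_\cL(\pi)$ is concentrated in degree zero, where it is the signature of
the fibre.

\subsection{The bundle associated to a circle action}

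By a \emph{Seifert sphere} we mean a smooth oriented integral homology 3-sphere
$\Sigma$ with an effective smooth circle action without fixed points. Its Borel
construction is a $\Sigma$-bundle over $\CP^\infty$. Choose a \emph{filling}
$E_\Sigma\to\CP^\infty$ of it as in Proposition \ref{prop:fill}. The fibres have
contractible interior, so there is a section $s$ through their interiors. Let
$\xi_\Sigma$ be the pullback along $s$ of the vertical tangent microbundle. By
Kister's theorem \cite{Kister} this is an oriented $\bR^4$-bundle over
$\CP^\infty$.

\begin{lem}\label{lem:loc}
Let $W$ be a compact oriented smooth 4-manifold with a smooth circle action
without fixed points, and suppose that $\partial W=\coprod_i-\Sigma_i$ for
Seifert spheres $\Sigma_i$. Let $\pi:E\to\CP^\infty$ be the union of the Borel
construction of $W$ with fillings $E_{\Sigma_i}$. Then
$e(\xi_{\Sigma_i})\neq0$ for all $i$, and for every polynomial $c$ we have
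\[
\kappa_c(\pi)=\sum_i\frac{c(\xi_{\Sigma_i})}{e(\xi_{\Sigma_i})}
\in\bQ[t^{\pm1}].
\]
In particular $\sum_i\cL(\xi_{\Sigma_i})/e(\xi_{\Sigma_i})=\sign(W)$.
\end{lem}

\begin{proof}
Abbreviate $E_i=E_{\Sigma_i}$ and $\xi_i=\xi_{\Sigma_i}$, and let $s_i$ be the
chosen section. Let $u_i\in H^4(E_i,\partial E_i)$ be the image of the Thom
class in $H^4(E_i,E_i\setminus s_i(\CP^\infty))$. It restricts to the
orientation class of each fibre, so it freely generates $H^*(E_i,\partial E_i)$
over $\bQ[t]$. Regarded as a class on $E$, it satisfies $\pi_!(u_i)=1$,
$s_i^*u_i=e(\xi_i)$, and $s_j^*u_i=0$ for $j\neq i$.

The stabilisers in $W$ are finite, so its Borel construction has the rational
cohomology of the 3-dimensional space $W/S^1$, and $t^2$ vanishes on it. Thus
for any $\alpha\in H^*(E)$ we can write $t^2\alpha=\sum_i\alpha_iu_i$ with
$\alpha_i\in\bQ[t]$, and then
\[
t^2\pi_!(\alpha)=\sum_i\alpha_i,\qquad t^2s_i^*\alpha=\alpha_i\,e(\xi_i).
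\]
The case $\alpha=1$ shows that $e(\xi_i)\neq0$, and the case
$\alpha=c(T_\pi E)$ gives the formula. The last claim is the family signature
theorem, since the fibre of $\pi$ has the same signature as $W$.
\end{proof}

The lemma applies to $W=\Sigma\times[0,1]$, so we may define
\[
\Phi(\Sigma):=\frac{\cL(\xi_\Sigma)}{e(\xi_\Sigma)}
=\sum_{k\geq0}\phi_k(\Sigma)\,t^{2k-2}.
\]
The same case of the lemma shows that this is independent of the filling and
that $\Phi(-\Sigma)=-\Phi(\Sigma)$. It is a power series version of the
Atiyah--Singer invariant of the action \cite[\S7]{AS}, though we will not use
this. It determines the characteristic classes of $\xi_\Sigma$, by
\begin{equation}\label{eq:recover}
e(\xi_\Sigma)=\frac{1}{\phi_0}\,t^2,\qquad
\cL_k(\xi_\Sigma)=\frac{\phi_k}{\phi_0}\,t^{2k}.
\end{equation}
For coprime $p,q\geq1$ let $\bS(p,q)$ be the unit sphere in $\bC^2$ with the
action $z\cdot(z_1,z_2)=(z^pz_1,z^qz_2)$. It is filled by a linear disc bundle,
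so
\begin{equation}\label{eq:linear}
\Phi(\bS(p,q))=\coth(pt)\coth(qt).
\end{equation}

\subsection{A family of Seifert spheres}

A closed oriented 3-manifold $Y$ with an effective fixed-point-free action of
$S^1=\bR/\bZ$ has an Euler number, which we normalise as
$\varepsilon(Y)=\int_Y\theta\wedge d\theta$. Here $\theta$ is any invariant
1-form taking the value 1 on the generating vector field. By Stokes' theorem
$\varepsilon$ is invariant under equivariant cobordisms without fixed points,
because on such a cobordism $d\theta\wedge d\theta$ is a basic 4-form and so is
zero. We use two standard facts about Seifert manifolds, see \cite{NR,Orlik}.
If the orbit space is $S^2$ and $\varepsilon(Y)\neq0$, then the order of
$H_1(Y;\bZ)$ is $|\varepsilon(Y)|$ times the product of the orders of the
exceptional orbits. If $Y$ is a homology sphere, then the orbit space is $S^2$
and two distinct free orbits have linking number $1/\varepsilon(Y)$.

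Say that a Seifert sphere has \emph{level} $A>0$ if its Euler number is $1/A$.
Then $A$ is the product of the orders of its exceptional orbits. For example,
$\bS(p,q)$ has level $pq$.

\begin{lem}\label{lem:move}
Let $\Sigma$ be a Seifert sphere of level $A$, and $b$ a positive integer with
$b\equiv1 \bmod A$. Then there are a Seifert sphere $\Sigma'$ of level $Ab$ and
an equivariant cobordism $W$, of signature zero and without fixed points, from
$Y=\Sigma\sqcup-\bS(A,1)\sqcup\bS(A,b)$ to $\Sigma'$. Hence
\[
\Phi(\Sigma')=\Phi(\Sigma)+\coth(At)\big(\coth(bt)-\coth(t)\big).
\]
\end{lem}

\begin{proof}
Suppose given two disjoint invariant solid tori $V,V'\subset Y$ and an
equivariant orientation-reversing diffeomorphism between them. Then we can
attach a round handle $V\times[0,1]$ to $Y\times[0,1]$ along
$(V\sqcup V')\times\{1\}$, keeping an orientation and a fixed-point-free action.
We form $W$ by doing this twice, along disjoint solid tori.

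The first handle joins neighbourhoods of a free orbit in $\Sigma$ and a free
orbit in $-\bS(A,1)$. The second joins neighbourhoods of the orbits $\{z_2=0\}$
in $-\bS(A,1)$ and in $\bS(A,b)$. These last neighbourhoods are copies of
$S^1\times D^2$ with weights $(A,1)$ and $(A,b)$, and we identify them by
$(u,w)\mapsto(u,u^{(b-1)/A}w)$. This is equivariant, and it reverses orientation
because $\bS(A,1)$ appears with a minus sign.

Let $\Sigma'$ be the outgoing boundary. Its orbit space is a connected sum of
three 2-spheres. Its exceptional orbits are those of $\Sigma$ together with one
of order $b$ (none if $b=1$), and
\[
\varepsilon(\Sigma')=\frac1A-\frac1A+\frac1{Ab}=\frac1{Ab}.
\]
So $H_1(\Sigma';\bZ)=0$, and $\Sigma'$ is a Seifert sphere of level $Ab$.

We have $H_2(W)\cong H_2(W,Y)\cong\bZ^2$, with basis given by the core annuli of
the two handles, closed up by Seifert surfaces in $Y$. The intersection form is
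non-degenerate, since the boundary components are homology spheres. The first
annulus can be displaced from itself through annuli of free orbits. So up to
sign the square of its class is the sum of the linking numbers of two free
orbits in $\Sigma$ and in $-\bS(A,1)$, which is $A-A=0$. A non-degenerate form
of rank two with a non-zero isotropic vector has signature zero. The formula
now follows from Lemma \ref{lem:loc} and \eqref{eq:linear}.
\end{proof}

For a sequence $a=(a_1,\ldots,a_n)$ of positive integers put $A_0=1$ and
$A_i=a_1\cdots a_i$, and call $a$ \emph{allowed} if $a_i\equiv1\bmod A_{i-1}$
for all $i$. Starting from $\bS(1,1)$ and applying Lemma \ref{lem:move}
repeatedly, we obtain for each allowed sequence a Seifert sphere $\Sigma(a)$ of
level $A_n$ with
\begin{equation}\label{eq:family}
\Phi(\Sigma(a))=\coth^2(t)+\sum_{i=1}^n\coth(A_{i-1}t)
\big(\coth(a_it)-\coth(t)\big).
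\end{equation}
For $a=(2,3,7)$ this is
\[
\coth(2t)\coth(3t)+\coth(6t)\big(\coth(7t)-\coth(t)\big)
=\frac{1}{42t^2}\Big(1-\frac{83}{3}t^2+\frac{13523}{45}t^4+\cdots\Big).
\]
Since $\cL_1=p_1/3$ and $\cL_2=(7p_2-p_1^2)/45$, this gives \eqref{eq:example}.

\subsection{The density argument}

\begin{prop}\label{prop:dense}
For each $m$, the vectors $(\phi_0(\Sigma(a)),\ldots,\phi_m(\Sigma(a)))$ with
$a$ allowed are Zariski dense in $\bC^{m+1}$.
\end{prop}

\begin{proof}
Take $n=2m+1$. By \eqref{eq:family} each $\phi_k(\Sigma(a))$ is given by a
Laurent polynomial $\phi_k$ in $a_1,\ldots,a_n$. Every allowed sequence can be
extended by one term in infinitely many ways, so by induction the allowed
sequences of length $n$ are Zariski dense in $\bC^n$. It therefore suffices to
show that the Laurent polynomials $\phi_0,\ldots,\phi_m$ are algebraically
independent, and this may be checked after the substitution
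\[
(a_1,\ldots,a_n)=(x_1,x_1^{-1},\ldots,x_m,x_m^{-1},y).
\]
Now $A_{2j-1}=x_j$ and $A_{2j}=1$, so \eqref{eq:family} becomes
\[
\coth(t)\coth(yt)+\sum_{j=1}^m\big(\coth(x_jt)\coth(t/x_j)-\coth^2(t)\big).
\]
The coefficient of $t^{2k-2}$ in $\coth(xt)\coth(t/x)$ is
$\sum_{i+l=k}\beta_i\beta_lx^{2(i-l)}$. This is a polynomial of degree $k$ in
$x^2+x^{-2}$, with leading coefficient $\beta_k\neq0$. Put
$q_k=\sum_j(x_j^2+x_j^{-2})^k$. Then $\phi_0=1/y$, and for $k\geq1$ the
difference $\phi_k-\beta_kq_k$ lies in $\bQ[y^{\pm1},q_1,\ldots,q_{k-1}]$. So
the field generated by $\phi_0,\ldots,\phi_m$ contains the $m+1$ algebraically
independent elements $y,q_1,\ldots,q_m$.
\end{proof}

Let $c=c(e,\cL_1,\ldots,\cL_m)$ be a non-zero polynomial, homogeneous of
cohomological degree $4r$. Then
\begin{equation}\label{eq:Fc}
F_c(\phi_0,\ldots,\phi_m):=\phi_0\cdot
c\Big(\frac1{\phi_0},\frac{\phi_1}{\phi_0},\ldots,\frac{\phi_m}{\phi_0}\Big)
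\end{equation}
is a non-zero Laurent polynomial, and
$c(\xi_\Sigma)/e(\xi_\Sigma)=F_c(\phi(\Sigma))\,t^{2r-2}$ by \eqref{eq:recover}.
By Proposition \ref{prop:dense} this is non-zero for some $\Sigma=\Sigma(a)$,
which proves Theorem \ref{thm:main}.

\section{Splitting off a contractible manifold}\label{sec:caps}

From now on manifolds are topological and not necessarily compact, submanifolds
are locally flat, and homology is integral. We fix an oriented homology 3-sphere
$\Sigma$. We use freely the annulus theorem, normal bundles, transversality and
generic immersions of surfaces in dimension four
\cite[Chapters 8 and 9]{FQ}, \cite{PRT}, as well as the following results.

\begin{enumerate}[(i)]
\item Every homology 3-sphere bounds a compact contractible 4-manifold, and any
homeomorphism between the boundaries of two such manifolds extends to a
homeomorphism between them \cite[9.3C]{FQ}, \cite[Remark 21.2]{DET}. In
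particular, one whose boundary is $S^3$ is a disc.

\item Let $F$ be a generically immersed surface in a 4-manifold, and $\mu,\mu'$
based meridians of $F$. The paths used to base them determine an arc from $F$ to
$F$. A finger move along this arc, which may be made in any neighbourhood of it,
changes the fundamental group of the complement of $F$ by adding the relation
$[\mu,\mu']=1$ \cite[Lecture I]{Casson}.

\item The disc embedding theorem \cite[5.1A]{FQ}, \cite[Theorem A]{PRT}. Let a
connected 4-manifold with finitely generated abelian fundamental group contain
finitely many properly and generically immersed discs with disjointly embedded
boundaries. Suppose that they have algebraically dual spheres $g_i$ with
$\lambda(g_i,g_j)=0=\tilde\mu(g_i)$, where $\lambda$ and $\tilde\mu$ are the
equivariant intersection and reduced self-intersection numbers. Then there are
disjointly embedded discs with the same framed boundaries.

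\item The sphere embedding theorem \cite[Theorem B]{PRT}. In a simply connected
spin 4-manifold, let $\sigma_i,\tau_i$ for $1\leq i\leq r$ be second homology
classes with $\sigma_i\cdot\tau_j=\delta_{ij}$ and $\tau_i\cdot\tau_j=0$. Then
the $\tau_i$ are represented by disjoint framed embedded spheres whose union has
simply connected complement.
\end{enumerate}

Call a connected spin 4-manifold $N$ with $\partial N=\Sigma$ \emph{admissible}
if $\pi_1(N)$ is finitely generated and abelian. For $V\subset N$ we write
$\mathring V$ for the interior of $V$ as a subset of $N$, so that $\mathring V$
may contain $\Sigma$. A \emph{cap} in $N$ is a compact simply connected
submanifold $C\subset N$ of codimension zero with $H_2(C)=0$, whose boundary
consists of $\Sigma$ and a 3-sphere in the interior of $N$. Gluing a disc to
this sphere gives a contractible manifold. Thus, by (i) and the annulus theorem,
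all caps are homeomorphic relative to $\Sigma$.

Write $C<C'$ if $C\subset\mathring C'$. In this case $C'\setminus\mathring C$ is
a simply connected homology cobordism between 3-spheres, and so for the same
reasons is homeomorphic to $S^3\times[0,1]$. For an open neighbourhood
$O\subset N$ of $\Sigma$, let $\cC(O)$ be the (discrete) poset of caps contained
in $O$. This section is devoted to the following result.

\begin{thm}\label{thm:caps}
If $N$ is admissible then $|\cC(N)|$ is contractible.
\end{thm}

If a collar of $\Sigma$ is replaced by a simply connected homology cobordism,
then any finite collection of caps acquires a lower bound. The new manifold is
homeomorphic to $N$, and we will find a homeomorphism whose support can be
avoided by a given family of caps. The family is moved out of the way using an
induction on connectivity. This is why abelian fundamental groups are allowed,
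although only the simply connected case will be applied.

\subsection{Changing the collar}

\begin{const}\label{const:P}
Choose $r\geq1$ disjoint smooth circles in the interior of $\Sigma\times[0,1]$
which normally generate the fundamental group. Do surgery on them, with framings
chosen so that the result $P$ is spin. Then $P$ is simply connected. Let
$S=S_1\sqcup\cdots\sqcup S_r$ be the union of the belt spheres. The complement
$P\setminus S$ is the complement of the circles. It has fundamental group
$\pi_1(\Sigma)$, so no first homology, and its second homology is free on
parallel copies of the $S_i$. Therefore $H_2(P)$ has a basis
$[S_1],\ldots,[S_r],\tau_1,\ldots,\tau_r$ with $[S_i]\cdot\tau_j=\delta_{ij}$.
As the intersection form is even, adding multiples of the $[S_i]$ to the
$\tau_j$ arranges that $\tau_i\cdot\tau_j=0$. By (iv) the $\tau_j$ are
represented by disjoint framed spheres $T=T_1\sqcup\cdots\sqcup T_r$, transverse
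to $S$, with $P\setminus T$ simply connected.

The group $\Gamma=\pi_1(P\setminus(S\cup T))$ is finitely generated, and is
normally generated by meridians of $S$. So it is generated by finitely many
based meridians of $S$. By (ii), finger moves of $T$ through $S$ make each of
these commute with a chosen meridian of each $T_j$. We make further such moves
so that $S\cup T$ is connected. All of them change $T$ only by an isotopy.

The meridians of $T$ now generate a central subgroup of $\Gamma$, with quotient
$\pi_1(P\setminus S)=\pi_1(\Sigma)$. The extension is split by the inclusion of
$\Sigma\times\{1\}$, so $\Gamma$ is the product of $\pi_1(\Sigma)$ and an
abelian group. But $H_1(P\setminus(S\cup T))$ is the cokernel of the map
$H_2(P)\to\bZ^{2r}$ given by intersecting with the $S_i$ and $T_j$, which is
zero. Hence
\begin{equation}\label{eq:Gamma}
\pi_1(\Sigma\times\{1\})\lra\pi_1(P\setminus(S\cup T))
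\quad\text{is an isomorphism.}
\end{equation}
Let $R\subset\Int(P)$ be a closed plumbing neighbourhood of $S\cup T$. Let $P_S$
and $P_T$ be the results of surgery on $S$ and on $T$, performed in the interior
of $R$. Then $P_S=\Sigma\times[0,1]$, while $P_T$ is simply connected and has
$H_2(P_T)=0$.

Finally, $P_T$ contains a cap $C_*$ of $\Sigma\times\{0\}$ which is disjoint
from $\Sigma\times\{1\}$. Indeed, removing a neighbourhood of an arc between the
two boundary components leaves a contractible manifold with boundary
$\Sigma\#-\Sigma$. By (i) it is the boundary connected sum of two contractible
manifolds, so the separating 2-sphere bounds a 3-ball in it. Together with a
normal 3-ball of the arc, this gives a 3-sphere which separates the boundary
components of $P_T$. Both sides are simply connected and have no second
homology.
\end{const}

For an admissible $N$ we glue along $\Sigma\times\{1\}=\partial N$ to form
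\[
N^+=P\cup N,\qquad N_S=P_S\cup N,\qquad N_T=P_T\cup N,\qquad M=N^+\setminus R,
\]
and identify their boundary $\Sigma\times\{0\}$ with $\Sigma$. The manifold $M$
is an open subset of each of the other three. The group $\pi_1(\Sigma)$ is
perfect, so it maps trivially to $\pi_1(N)$. Together with \eqref{eq:Gamma},
this shows that all four manifolds have fundamental group $\pi_1(N)$. They are
spin, and so are admissible.

\begin{lem}\label{lem:homeo}
Let $U\subset\Int(N^+)$ be an open neighbourhood of $R$ such that $U\setminus R$
is connected and $\pi_1(U\setminus R)\to\pi_1(M)$ is injective. Then there are a
compact set $Z$ with $R\subset Z\subset U$ and a homeomorphism $N_S\to N_T$
which is the identity on $N^+\setminus Z$.
\end{lem}

\begin{proof}
The manifold $\partial R$ is connected and $\pi_1(\partial R)\to\pi_1(R)$ is
onto. A push-off of $\partial R$ lies in $P\setminus R$, whose fundamental group
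is perfect by \eqref{eq:Gamma}. So $\pi_1(\partial R)$ maps trivially to
$\pi_1(M)$, and hence to $\pi_1(U\setminus R)$. By van Kampen's theorem
$\pi_1(U\setminus(S\cup T))\to\pi_1(U)$ is an isomorphism and
$\pi_1(R)\to\pi_1(U)$ is trivial. Thus $\pi_1(U)$ is finitely generated abelian
and, basing the spheres within $R$, we have
$\lambda(S_i,T_j)=\delta_{ij}\in\bZ[\pi_1(U)]$.

We can now use the Whitney trick in $U$, exactly as in the proof of the
$s$-cobordism theorem \cite[Chapter 7]{FQ}, \cite[Chapter 20]{DET}. Let us
recall how. Nullhomotopies of the meridians give immersed spheres geometrically
dual to the collection $S\cup T$, and these may be taken to be framed as $U$ is
spin. Pair up the excess points of $S\cap T$ by immersed Whitney discs. Correct
their framings by boundary twists, and then tube them into the dual spheres so
that their interiors miss $S\cup T$. At one corner of each Whitney disc take the
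Clifford torus, cap it by meridional discs tubed into the dual spheres, and
contract. The resulting spheres miss $S\cup T$, are algebraically dual to the
Whitney discs, and have vanishing $\lambda$ and $\tilde\mu$. Applying (iii) in
the exterior of $S\cup T$ in $U$ gives disjoint framed embedded Whitney discs.

The Whitney moves give a compactly supported homeomorphism $g$ of $U$ such that
$S_i$ meets $g(T_j)$ transversely in one point if $i=j$, and not at all
otherwise. The $S_i\cup g(T_i)$ have disjoint neighbourhoods in $U$, each a
punctured $S^2\times S^2$, and surgery on either sphere turns such a
neighbourhood into a 4-disc. So $N_S$ is homeomorphic to the result of surgery
on $g(T)$, by a map which is the identity outside these neighbourhoods. Compose
this with the homeomorphism to $N_T$ induced by $g^{-1}$.
\end{proof}

\subsection{Moving caps off a disc}

We shall use the carrier lemma \cite[Lemma 10.1]{Bjorner}. Let $K$ be a
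simplicial complex of dimension at most $k$, and let $\sigma\mapsto X_\sigma$
assign subspaces of a space $X$ to its simplices, preserving inclusions. If
every $X_\sigma$ is $(k-1)$-connected then there is a map $K\to X$ which is
\emph{carried} by these subspaces, meaning that it sends each $\sigma$ into
$X_\sigma$. If every $X_\sigma$ is contractible then any two such maps are
homotopic. Here $(-1)$-connected means non-empty. For a simplex $\sigma$ of
$|\cC(O)|$ we write $C_\sigma$ for its largest vertex. The subposet of caps
which are $\leq C$ has a largest element, so it is contractible.

\begin{lem}\label{lem:disc}
Let $k\geq0$, and assume that $|\cC(N)|$ is $(k-1)$-connected for all admissible
$N$. Let $M$ be any admissible manifold, $O$ and $O'$ disjoint open subsets of
$M$ with $\Sigma\subset O$, and $\ell$ a loop in $O'$ which is nullhomotopic in
$M$. Let $\psi:K\to|\cC(O)|$ be a map from a finite complex of dimension at most
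$k$. Then there is a map $f:D^2\to\Int(M)$, whose boundary lies in $O'$ and is
freely homotopic there to $\ell$, such that $\psi$ is homotopic in $|\cC(O)|$ to
a map into $|\cC(O\setminus f(D^2))|$.
\end{lem}

\begin{proof}
By cellular approximation we may suppose that $\psi$ is the inclusion of the
$k$-skeleton of a finite subposet $\{C_1,\ldots,C_n\}$. Number it so that
$C_i<C_j$ implies $i<j$. Start with any generic immersion $f$ with the required
boundary. We will change $f$ by finger moves inside $O$, and construct compact
connected submanifolds $V_1,\ldots,V_n$ of codimension zero, so that
\begin{enumerate}[(a)]
\item $\Sigma\subset\mathring V_i$ and
$V_i\subset\mathring C_i\setminus f(D^2)$,
\item $\pi_1(V_i)$ is abelian,
\item $V_h\subset\mathring V_i$ whenever $C_h<C_i$.
\end{enumerate}

Suppose that $V_1,\ldots,V_{j-1}$ have been constructed. Push the boundary
3-sphere of $C_j$ slightly inwards, off the double points of $f$, and make it
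transverse to $f$. This gives a cap $C'<C_j$ with $C_i<C'$ whenever $C_i<C_j$,
such that $F=f(D^2)\cap C'$ is a compact surface, properly and generically
immersed in $C'$. The group $\pi_1(C'\setminus F)$ is finitely generated, and as
$C'$ is simply connected it is normally generated by meridians. So it is
generated by finitely many based meridians. By (ii) there are finitely many
disjoint arcs in $\Int(C')$, meeting $F$ in just their endpoints, such that
finger moves along them make this group abelian.

These arcs may run through the $V_i$ with $i<j$, so before making the moves we
drill them out. By small isotopies of the $V_i$, which preserve (a)--(c), make
the arcs transverse to each $\partial V_i$. The endpoints of the arcs are not in
$V_i$, so the arcs meet $V_i$ in finitely many properly embedded intervals. For
$i=1,\ldots,j-1$ in turn, delete from $V_i$ an open tubular neighbourhood of
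these intervals, so thin that its closure misses the already modified $V_h$ with
$h<i$. The intervals have codimension three, so $V_i$ stays connected and its
fundamental group is unchanged. Thus (a)--(c) still hold.

Now make the finger moves, in a neighbourhood of the arcs which misses
$V_1,\ldots,V_{j-1}$. Let $V_j$ be the complement in $C'$ of an open regular
neighbourhood of the new surface $F$, so thin that its closure misses
$\Sigma$ and $V_1,\ldots,V_{j-1}$. Then (a)--(c) hold for $V_1,\ldots,V_j$, and
the construction continues.

Each $\mathring V_i$ is admissible, so $|\cC(\mathring V_i)|$ is
$(k-1)$-connected. Assign this space to those simplices $\sigma$ with
$C_\sigma=C_i$. By (c) and the carrier lemma there is a map $\psi'$ carried by
these spaces, and by (a) it lands in $|\cC(O\setminus f(D^2))|$. Both $\psi$ and
$\psi'$ are carried by the contractible spaces $|\cC(O)_{\leq C_\sigma}|$, so
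they are homotopic.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:caps}]
We show by induction on $k\geq-1$ that $|\cC(N)|$ is $k$-connected for all
admissible $N$. Lemma \ref{lem:homeo} with $U=\Int(N^+)$ shows that
$N\cong N_S\cong N_T$ relative to $\Sigma$. As $N_T$ contains the cap $C_*$,
this gives the case $k=-1$.

Let $k\geq0$, let $Q\subset\cC(N)$ be a finite subposet, and let $K$ be the
$k$-skeleton of $|Q|$. We must show that $K\to|\cC(N)|$ is nullhomotopic. The
rules $C\mapsto P_S\cup C$ and $C\mapsto P_T\cup C$ define maps
\[
j_S:K\lra|\cC(N_S)|,\qquad j_T:K\lra|\cC(N_T)|.
\]
Compressing $P_S$ into a collar of $\Sigma$ which lies in every $C\in Q$ gives a
homeomorphism $N_S\to N$ taking $P_S\cup C$ to $C$. So it suffices to show that
$j_S$ is nullhomotopic. The map $j_T$ is nullhomotopic, because
$C_*<P_T\cup C$ for all $C$.

For $C\in Q$ the open subset $M_C=(P\setminus R)\cup\mathring C$ of $M$ is
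simply connected by \eqref{eq:Gamma}, and so is admissible. By induction and the
carrier lemma there is a map $\psi:K\to|\cC(M)|$ carried by the spaces
$|\cC(M_{C_\sigma})|$. Every cap in $M_C$ is smaller than $P_S\cup C$ in $N_S$,
and smaller than $P_T\cup C$ in $N_T$. By the carrier lemma again, $\psi$ is
homotopic to $j_S$ in $|\cC(N_S)|$ and to $j_T$ in $|\cC(N_T)|$.

Next we construct open sets $R\subset U_0\subset U_1\subset\cdots$, with compact
closures in $\Int(N^+)$ and with each $U_i\setminus R$ connected, together with
maps
\[
\psi_i:K\lra|\cC(N^+\setminus\overline{U}_i)|
\]
which are homotopic to $\psi$ in $|\cC(M)|$. A map from $K$ involves only
finitely many caps, whose union is compact. So we may take $\psi_0=\psi$ and let
$U_0$ be the union of $R$ with a thin open collar. Suppose given $U_i$, $\psi_i$
and a loop $\ell_i$ in $U_i\setminus R$ which is nullhomotopic in $M$. Apply
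Lemma \ref{lem:disc} with $O=N^+\setminus\overline U_i$ and $O'=U_i\setminus R$,
obtaining a disc $f$ and a map $\psi_{i+1}$. Let $U_{i+1}$ be the union of $U_i$
with a connected open neighbourhood of $f(D^2)$ in $\Int(M)$, whose closure is
compact and misses the caps involved in $\psi_{i+1}$. Then $\ell_i$ is
nullhomotopic in $U_{i+1}\setminus R$.

Each $U_i\setminus R$ has only countably many free homotopy classes of loops. By
a diagonal enumeration we can therefore choose the $\ell_i$ so that every such
class which is trivial in $M$ is dealt with at some later stage. The union
$U=\bigcup_iU_i$ then satisfies the hypotheses of Lemma \ref{lem:homeo}. The
compact set $Z$ provided by that lemma lies in some $U_i$. Hence the
homeomorphism $N_S\to N_T$ induces an isomorphism $\cC(N_S)\to\cC(N_T)$ which is
the identity on $\cC(N^+\setminus\overline U_i)$. The map $\psi_i$ is
nullhomotopic in $|\cC(N_T)|$, being homotopic to $j_T$. So it is nullhomotopic
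in $|\cC(N_S)|$, where it is homotopic to $j_S$.
\end{proof}

\section{Proof of Proposition \ref{prop:fill}}\label{sec:fill}

We first translate Theorem \ref{thm:caps} into a statement about spaces of
embeddings. Let $\Delta$ be a compact contractible manifold with boundary
$\Sigma$, and $C_0$ the complement of the interior of a 4-disc in
$\Int(\Delta)$. Put $C_s=C_0\cup S^3\times[0,s]$ and
$C_\infty=C_0\cup S^3\times[0,\infty)$. For an admissible $N$ let $\Emb(N)$ be
the space of open embeddings $C_\infty\to N$ which are the identity on $\Sigma$,
with the compact-open topology.

\begin{lem}\label{lem:emb}
If $N\subset N'$ is an open inclusion of admissible manifolds, then
$\Emb(N)\to\Emb(N')$ is a weak homotopy equivalence.
\end{lem}

\begin{proof}
As $N$ contains a cap, it is enough to show that $\Emb(\mathring C)\to\Emb(N)$
is a weak equivalence for every cap $C$ in every admissible $N$.

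Consider the open subsets
$X_C=\{\iota\in\Emb(N)\mid\iota(C_0)\subset\mathring C\}$. For a fixed $\iota$,
the poset of those $C$ with $\iota\in X_C$ contains $\iota(C_s)$ for all
$0<s<\infty$, and any finite subset of it has a lower bound of this form. So
this poset is contractible. By \cite[Theorem A.3.1]{Lurie} this condition
implies that
\[
\operatorname*{hocolim}_{C\in\cC(N)}X_C\lra\Emb(N)
\]
is a weak equivalence.

A compact family in $X_C$ sends some $C_s$ with $s>0$ into $\mathring C$.
Precomposing with an isotopy which shrinks $C_\infty$ into $C_s$ and fixes $C_0$
deforms the family into $\Emb(\mathring C)$, and preserves this subspace. So
$\Emb(\mathring C)\to X_C$ is a weak equivalence. If $C<C'$ then the region
between them is a product, so the inclusion $\mathring C\to\mathring C'$ is
isotopic through embeddings to a homeomorphism, and
$\Emb(\mathring C)\to\Emb(\mathring C')$ is a homotopy equivalence. Thus all
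maps in the diagram $C\mapsto X_C$ are weak equivalences. By Quillen's lemma
\cite[\S1]{Quillen}, each $X_C$ is then the homotopy fibre of the map from the
homotopy colimit to $|\cC(N)|$. The latter space is contractible by Theorem
\ref{thm:caps}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
The restriction homomorphism $\Homeo^+(\Delta)\to\Homeo^+(\Sigma)$ is surjective
by (i), and is a Serre fibration because $\Sigma$ has a collar. Let $G$ be its
kernel. We show that every map $f:S^k\to G$, with $k\geq0$, is nullhomotopic.
Restriction then induces a weak equivalence of classifying spaces, and the
proposition follows by lifting the classifying map of the given bundle.

Form $M$, $N_S$ and $N_T$ from $N=\Delta$. The group $G$ acts on these manifolds
by extending by the identity, and by Lemma \ref{lem:emb} the $G$-equivariant
maps
\[
\Emb(N_S)\longleftarrow\Emb(M)\lra\Emb(N_T)
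\]
are weak equivalences. An embedding with image $\mathring C_*\subset P_T$ is a
$G$-fixed point of $\Emb(N_T)$. Choose $\iota\in\Emb(M)$ mapping to its path
component. The map $z\mapsto f_z\circ\iota$ is then nullhomotopic in
$\Emb(N_T)$, hence in $\Emb(M)$, and hence in $\Emb(N_S)$. Extend it to a family
$\iota_z\in\Emb(N_S)$ parametrised by $z\in D^{k+1}$.

By the parametrised isotopy extension theorem \cite{EK},
\cite[\S6]{Siebenmann}, there is a map $g:D^{k+1}\to\Homeo_\partial(N_S)$ with
$g_z\circ\iota=\iota_z$ on $C_0$. For $z\in S^k$ the homeomorphism
$g_z^{-1}f_z$ is the identity on $\iota(C_0)$. The closure of the complement of
$\iota(C_0)$ in $N_S\cong\Delta$ is contractible and has boundary $S^3$, so it
is a disc. By the Alexander trick $z\mapsto g_z^{-1}f_z$ is nullhomotopic. Since
$g$ is defined on $D^{k+1}$, it follows that $f$ is nullhomotopic in
$\Homeo_\partial(N_S)$. Finally, $N_S$ is obtained from $\Delta$ by attaching a
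collar, so $G\to\Homeo_\partial(N_S)$ is a homotopy equivalence.
\end{proof}

\section{Bundles over $S^8$ and bundles of closed 4-manifolds}\label{sec:more}

In the lowest degree in which they differ from vector bundles, the bundles of
Theorem \ref{thm:main} can be replaced by a bundle over a sphere.

\begin{thm}\label{thm:sphere}
There is an $\bR^4$-bundle over $S^8$ with $p_2\neq0$. In particular
$\pi_7(\Top(4)/\mathrm{O}(4))\otimes\bQ\neq0$.
\end{thm}

\begin{proof}
The map $\Top(4)/\mathrm{O}(4)\to\Top/\mathrm{O}$ is 5-connected
\cite[8.7A]{FQ}, so $\pi_i(\Top(4)/\mathrm{O}(4))$ is finite for $i\leq4$.
Comparing with $B\mathrm{SO}(4)$ shows that the homotopy fibre $F$ of
\[
(e,p_1):B\STop(4)_\bQ\lra K(\bQ^2,4)
\]
is 5-connected. By the Serre spectral sequence, a class of degree 8 which
vanishes on $F$ is a polynomial in $e$ and $p_1$. So by Theorem \ref{thm:main}
the class $p_2$ is non-zero on $F$. The rational Hurewicz theorem gives
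$\pi_8(F)\cong H_8(F;\bQ)$, and therefore $p_2$ is non-zero on
$\pi_8(B\STop(4))$. The second claim follows because $\pi_8(B\mathrm{SO}(4))$ is
finite.
\end{proof}

The class used in \cite{RW} is the block bundle version of
$\kappa_{e^2}-\kappa_{p_n}$. In dimension four we can evaluate it on an actual
fibre bundle. Apply Lemma \ref{lem:loc} to the cobordism of Lemma
\ref{lem:move} which produces $\Sigma(2,3,7)$ from $\Sigma(2,3)$. Three of its
four boundary components have the characteristic classes of vector bundles, so
\eqref{eq:example} gives $\kappa_{e^2}-\kappa_{p_2}=\frac{1152}{42}t^2\neq0$.
More generally we have the following. It is the topological counterpart of a
theorem of Ebert \cite{Ebert}, by which $\kappa_c$ is non-zero on some smooth
bundle of closed oriented 4-manifolds for every non-zero
$c\in H^{4r}(B\mathrm{SO}(4);\bQ)$ with $r\geq2$.

\begin{thm}\label{thm:MMM}
Let $c\in\bQ[e,p_1,p_2,\ldots]$ be non-zero and homogeneous of degree $4r\geq8$.
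Then $\kappa_c$ is non-zero in rational cohomology for some oriented topological
bundle of closed 4-manifolds.
\end{thm}

\begin{proof}
Suppose that $\kappa_c$ always vanishes. Let $F=F_c$ be as in \eqref{eq:Fc} with
$m=r$, and let $\phi^{p,q}$ be the vector of the first $r+1$ coefficients of
\eqref{eq:linear}. Lemma \ref{lem:loc} for the manifolds $\Sigma(a)\times[0,1]$,
together with Proposition \ref{prop:dense}, shows that $F(-\phi)=-F(\phi)$.
Applied to the cobordisms of Lemma \ref{lem:move}, it then gives
\[
F(\phi+\phi^{A,b}-\phi^{A,1})=F(\phi)+F(\phi^{A,b})-F(\phi^{A,1}),
\qquad A=1/\phi_0,
\]
for each $\phi=\phi(\Sigma(a))$ and infinitely many $b$. By Proposition
\ref{prop:dense} this is an identity of rational functions of $\phi$ and $b$.

Differentiate it with respect to $\phi_j$, where $j\geq1$. We find that
$\partial F/\partial\phi_j$ is unchanged by the move of Lemma \ref{lem:move}. So
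it takes the same value at every $\phi(\Sigma(a))$, and by density it is
constant. Thus $F$ is the sum of a linear form in $\phi_1,\ldots,\phi_r$ and a
function of $\phi_0$. As $c$ is homogeneous, this means that
$c=\lambda\cL_r+\mu e^r$ with $\lambda,\mu\in\bQ$. The classes $\cL_r$ and $e^r$
are linearly independent on $B\mathrm{SO}(4)$, since $\beta_r\neq0$. So $c$ is
non-zero there, which contradicts Ebert's theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic
operators: III}, Ann. of Math. (2) \textbf{87} (1968), 546--604.

\bibitem{DET} S.~Behrens, B.~Kalm\'ar, M.~H. Kim, M.~Powell and A.~Ray (eds.),
\emph{The disc embedding theorem}, Oxford University Press, 2021.

\bibitem{Bjorner} A.~Bj\"orner, \emph{Topological methods}, Handbook of
combinatorics, Elsevier, 1995, 1819--1872.

\bibitem{Casson} A.~Casson, \emph{Three lectures on new-infinite constructions
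in 4-dimensional manifolds}, \`A la recherche de la topologie perdue, Progr.
Math. 62, Birkh\"auser, 1986, 201--244.

\bibitem{Ebert} J.~Ebert, \emph{Algebraic independence of generalized
MMM-classes}, Algebr. Geom. Topol. \textbf{11} (2011), 69--105.

\bibitem{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of
imbeddings}, Ann. of Math. (2) \textbf{93} (1971), 63--88.

\bibitem{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds},
Princeton University Press, 1990.

\bibitem{GRW} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence
of topological Pontryagin classes}, J. Reine Angew. Math. \textbf{802} (2023),
287--305; arXiv:2208.11507.

\bibitem{GRWAlex} S.~Galatius and O.~Randal-Williams, \emph{The Alexander trick
for homology spheres}, arXiv:2308.15607.

\bibitem{Kister} J.~M. Kister, \emph{Microbundles are fibre bundles}, Ann. of
Math. (2) \textbf{80} (1964), 190--199.

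\bibitem{KKop} M.~Krannich and A.~Kupers, \emph{$\infty$-operadic foundations
for embedding calculus}, preprint, 2024.

\bibitem{KK} M.~Krannich and A.~Kupers, \emph{Pontryagin--Weiss classes and a
rational decomposition of spaces of homeomorphisms}, arXiv:2504.20265.

\bibitem{Kupers} A.~Kupers, \emph{Some finiteness results for groups of
automorphisms of manifolds}, Geom. Topol. \textbf{23} (2019), 2277--2333.

\bibitem{LX} J.~Lin and Y.~Xie, \emph{Configuration space integrals and formal
smooth structures}, arXiv:2310.14156.

\bibitem{Lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{NR} W.~D. Neumann and F.~Raymond, \emph{Seifert manifolds, plumbing,
$\mu$-invariant and orientation reversing maps}, Lecture Notes in Math. 664,
Springer, 1978, 163--196.

\bibitem{Orlik} P.~Orlik, \emph{Seifert manifolds}, Lecture Notes in Math. 291,
Springer, 1972.

\bibitem{OP} P.~Orson and M.~Powell, \emph{Mapping class groups of simply
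connected 4-manifolds with boundary}, J. Differential Geom. (2025).

\bibitem{PRT} M.~Powell, A.~Ray and P.~Teichner, \emph{The 4-dimensional disc
embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem{Quillen} D.~Quillen, \emph{Higher algebraic $K$-theory: I}, Lecture
Notes in Math. 341, Springer, 1973, 85--147.

\bibitem{RW} O.~Randal-Williams, \emph{An upper bound for the pseudoisotopy
stable range}, Math. Ann. \textbf{368} (2017), 1081--1094.

\bibitem{RWsign} O.~Randal-Williams, \emph{The family signature theorem}, Proc.
Roy. Soc. Edinburgh Sect. A \textbf{154} (2024).

\bibitem{Siebenmann} L.~C. Siebenmann, \emph{Deformation of homeomorphisms on
stratified sets}, Comment. Math. Helv. \textbf{47} (1972), 123--163.

\bibitem{Weiss} M.~S. Weiss, \emph{Rational Pontryagin classes of Euclidean
fiber bundles}, Geom. Topol. \textbf{25} (2021), 3351--3424; arXiv:1507.00153.

\end{thebibliography}
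\end{document}
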